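# The cone conjecture for rationally connected Calabi–Yau pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the effective cone conjecture for rationally connected klt Calabi–Yau pairs of every dimension. With the existence of minimal models, this gives the Morrison–Kawamata–Totaro conjecture for their nef and movable cones. With abundance, it gives the Calabi–Yau case of the McKernan–Prokhorov boundedness conjecture. We also prove finiteness of minimal models when the Iitaka fibres are rationally connected, and the cone conjecture for all uniruled Calabi–Yau threefold pairs. The main new result says that every big divisor is equivalent to an effective divisor with bounded support on a bounded model.

## 1. Introduction

We work over $\mathbb C$. A *Calabi–Yau pair* is a projective klt pair $(X,B)$, with $B\ge0$ an $\mathbb R$-divisor, such that $K_X+B\equiv0$. Let $\operatorname{Eff}(X)\subset N^1(X)$ be the cone spanned by effective divisors, and put
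$$\operatorname{Nef}^e=\operatorname{Nef}\cap\operatorname{Eff},\qquad \operatorname{Mov}^e=\overline{\operatorname{Mov}}\cap\operatorname{Eff}.$$
Let $\operatorname{PsAut}(X,B)$ be the group of birational self-maps that are isomorphisms in codimension one and preserve $B$.

**Cone conjecture** (Morrison [Mor], Kawamata [Kaw], Totaro [Tot]). *Let $(X,B)$ be a $\mathbb Q$-factorial Calabi–Yau pair. Then the actions of $\operatorname{Aut}(X,B)$ on $\operatorname{Nef}^e(X)$ and of $\operatorname{PsAut}(X,B)$ on $\operatorname{Mov}^e(X)$ have rational polyhedral fundamental domains.*

The *effective cone conjecture* [GLSW] asserts the same for $\operatorname{PsAut}(X,B)$ acting on $\operatorname{Eff}(X)$.

### Previous results

Totaro [Tot] proved the conjecture for surfaces, following Sterk, Looijenga, Namikawa and Kawamata. In higher dimension it is known for varieties of Fano type [BCHM], abelian varieties [PS], hyperkähler manifolds [Mar, AV], certain finite quotients [Gac], and various explicit families. F. Xu [X1, X2] proved it when $\kappa(X,-K_X)\ge\dim X-2$, and in some further threefold cases. For rationally connected pairs it was open already in dimension three.

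Serebrennikov [S1, S2] proved a consequence of the conjecture in all dimensions: the big movable integral classes *of a fixed volume* form finitely many orbits. He also showed that finiteness of good minimal models is equivalent to the existence of bounded polarizations on them.

Rationally connected $\epsilon$-lc Calabi–Yau varieties are bounded in dimension two [Ale]. In higher dimension they were known to be bounded only up to isomorphism in codimension one, by Birkar [B4], following [CDHJS, BDS].

### Results

**Theorem A.** *The effective cone conjecture holds for every $\mathbb Q$-factorial Calabi–Yau pair $(X,B)$ with $X$ rationally connected, in every dimension.*

Theorem A needs neither of the following two statements, but several of its consequences do.

- **(MM$_d$)** If $(X,\Delta)$ is a projective $\mathbb Q$-factorial klt pair of dimension $d$, and $K_X+\Delta$ is $\mathbb R$-linearly equivalent to an effective divisor, then some $(K_X+\Delta)$-MMP terminates.
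- **(Ab$_d$)** If $(X,\Delta)$ is a projective klt pair of dimension $d$ with rational boundary, and $K_X+\Delta$ is nef, then it is semiample.

(MM$_d$) holds for $d\le5$ by [B1] and [B2, Theorem 4.1], and (Ab$_d$) holds for $d\le3$ by [KMM]. The recent preprint [OAI] proves (Ab$_d$), and nonvanishing for smooth projective varieties, in every dimension. By [Has] and [B2, Theorem 4.1], nonvanishing implies (MM$_d$). **With [OAI], Theorems B, C and D therefore hold in all dimensions.** We keep the hypotheses in the statements to show where that preprint is used.

**Theorem B.** *Assume (MM$_d$). The nef and movable cone conjectures hold for every rationally connected $\mathbb Q$-factorial Calabi–Yau pair of dimension $d$.*

The next theorem is the Calabi–Yau case of the conjecture of McKernan and Prokhorov [MP].

**Theorem C.** *Assume (MM$_d$) and (Ab$_d$), and fix $\epsilon>0$. The rationally connected $\epsilon$-lc Calabi–Yau pairs of dimension $d$ whose nonzero coefficients are at least $\epsilon$ are log bounded. In particular, the rationally connected projective klt $d$-folds with $K_X\equiv0$ form a bounded family.*

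The finiteness conjecture studied in [S2] follows for rationally connected fibres of any dimension.

**Theorem D.** *Assume (MM$_d$). Let $(X,B)$ be a projective klt pair of dimension $d$. Suppose that $K_X+B$ is semiample and that the contraction it defines has rationally connected general fibre. Then, up to isomorphism, only finitely many projective klt pairs are crepant birational to $(X,B)$.*

We also obtain results for varieties that are not rationally connected.

**Theorem E.**

1. *Suppose the effective cone conjecture holds for varieties of dimension at most $m$ with canonical singularities and $K\sim0$. Then it holds for all Calabi–Yau pairs of dimension at most $m$, and for all uniruled ones of dimension $m+1$.*
2. *The nef, movable and effective cone conjectures hold for all uniruled $\mathbb Q$-factorial Calabi–Yau pairs of dimension three. This includes every such threefold pair with $B\ne0$.*
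3. *Let $(X,0)$ be a $\mathbb Q$-factorial Calabi–Yau pair of dimension $d$, for example a Calabi–Yau manifold. Suppose a finite group $G\subset\operatorname{Aut}(X)$ acts trivially on $N^1(X)$, and $X/G$ is rationally connected. Then $X$ satisfies the effective cone conjecture and, assuming (MM$_d$), the nef and movable ones.*

We do not prove the cone conjecture for general canonical varieties with trivial canonical class. By Theorem E(1), that is the remaining case of the effective cone conjecture.

### The idea

Suppose $B\ne0$, and let $P$ be nef and big. As in the Noether–Fano method, take the least $\tau$ such that $K_X+\tau P$ is pseudo-effective. This divisor defines a birational Fano type fibration onto a smaller variety $Z$, and
$$\tau P\sim_{\mathbb R}B+(\text{exceptional divisors})+(\text{pullback of an ample divisor on }Z).$$
We then repeat the construction on $Z$.

Towers of Fano fibrations were used in [DS, BDS, B4] to find one bounded model of $X$. Our tower is adapted to $P$, and it also bounds the *support* of a representative of $P$, however large the volume of $P$ is. Serebrennikov's theorem then shows that the classes of the components of these supports form finitely many orbits.

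## 2. Conventions and quoted results

A *contraction* is a projective morphism $f$ of normal varieties with $f_*\mathcal O=\mathcal O$. A *birational contraction* is a birational map of normal projective varieties whose inverse contracts no divisor. It is *small* if it contracts no divisor either.

For a birational contraction $\varphi$ resolved by morphisms $p,q$, we put $\varphi^*=p_*q^*$. We call $\varphi$ *$D$-nonpositive* if $p^*D\ge q^*\varphi_*D$.

A Calabi–Yau pair satisfies $K_X+B\sim_{\mathbb R}0$ [Nak, Amb]. Its image under a birational contraction is therefore a Calabi–Yau pair with the same log discrepancies. On a rationally connected variety, numerically trivial $\mathbb Q$-Cartier divisors are $\mathbb Q$-linearly trivial.

If $X$ is not $\mathbb Q$-factorial, then $N^1(X)$, $\operatorname{Eff}(X)$ and its interior $\operatorname{Big}(X)$ refer to a small $\mathbb Q$-factorialization. They are invariant under small maps.

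The algebraic closure of the function field of a complex variety is isomorphic to $\mathbb C$. Hence all results apply to geometric generic fibres.

We use the following results.

**(F1)** [BCHM]. Let $(X,\Delta)$ be klt. Any finite set of exceptional divisors of log discrepancy at most $1$ is the set of exceptional divisors of a projective birational morphism from a $\mathbb Q$-factorial variety. Suppose $X$ is $\mathbb Q$-factorial and projective over a base, $K_X+\Delta$ is pseudo-effective over the base, and $\Delta$ or $K_X+\Delta$ is big over the base. Then some MMP ends with a good minimal model over the base.

**(F2)** [B3, Theorem 1.3]. Fix $d,r,\epsilon$. Consider projective $\epsilon$-lc pairs $(X,\Delta)$ of dimension $d$, with nonzero coefficients at least $\epsilon$, that admit a contraction $g:X\to Z$ such that:

- $-K_X$ is big over $Z$, and $K_X+\Delta\sim_{\mathbb R}g^*L$;
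- some very ample $H$ on $Z$ has $H^{\dim Z}\le r$ and $H-L$ ample.

These pairs are log bounded. Here $Z$ may be a point, and $g$ may be birational.

**(F3)** [B4, Theorems 1.1 and 1.7, Corollary 1.8]. Let $(X,B)$ range over the rationally connected $\epsilon$-lc Calabi–Yau pairs of dimension $d$ with rational boundary. The bases $Z$ of contractions $X\to Z$ with $-K_X$ big over $Z$ are bounded up to isomorphism in codimension one. Moreover, there is $I=I(d)$ such that $IK_X\sim0$ for every rationally connected Calabi–Yau pair $(X,0)$ of dimension $d$.

**(F4)** [Amb, Theorem 0.2 and Proposition 4.6]. Let $(X,B)$ be a Calabi–Yau pair with rational boundary. The target of any contraction of $X$ underlies a Calabi–Yau pair with rational boundary. The group $\operatorname{Aut}^0(X,B)$ is an abelian variety.

**(F5)** [Dru, Gon]. Let $(X,\Delta)$ be a projective $\mathbb Q$-factorial klt pair with rational boundary. If $K_X+\Delta$ has numerical dimension $\kappa_\sigma=0$, then some MMP ends with a minimal model.

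**(F6)** [S2, Theorem D; see also S1]. Let $(X,B)$ be a $\mathbb Q$-factorial Calabi–Yau pair with rational boundary, and fix $C$. Consider small maps $X\dashrightarrow X'$ and very ample divisors $H$ on $X'$ with $H^{\dim X}\le C$. The classes in $N^1(X)$ of the strict transforms of these $H$ form finitely many $\operatorname{PsAut}(X,B)$-orbits.

**(F7)** (Shokurov; see [B1, II, Proposition 3.2]). Let $(X,B)$ be $\mathbb Q$-factorial, klt and projective over $S$, with $B$ rational and $K_X+B\sim_{\mathbb Q}0$ over $S$. In the cone spanned by finitely many effective $\mathbb Q$-divisors, the divisors nef over $S$ form a rational polyhedral cone.

**(F8)** [Loo, Theorem 3.8 and §4]. Let $V$ be a finite-dimensional real vector space with a lattice. Let $\mathcal K\subset V$ be an open convex cone whose closure contains no line, and let $\mathcal K^+$ be the convex hull of the rational points of $\overline{\mathcal K}$. Let $\Gamma\subset GL(V)$ preserve $\mathcal K$ and the lattice, and let $\Pi\subset\overline{\mathcal K}$ be a rational polyhedral cone.

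- (Siegel property.) Only finitely many $\gamma\in\Gamma$ satisfy $\gamma\Pi\cap\Pi\cap\mathcal K\ne\varnothing$.
- If $\mathcal K\subset\Gamma\Pi$, then $\Gamma\Pi=\mathcal K^+$, the action on $\mathcal K^+$ has a rational polyhedral fundamental domain, and $\Gamma$ is finitely generated.

By (F8), the effective cone conjecture is equivalent to the following property.

> **(E)** There is a cone $\Pi$, spanned by finitely many effective $\mathbb Q$-divisors, such that $\operatorname{Big}(X)\subset\operatorname{PsAut}(X,B)\cdot\Pi$.

Indeed, (E) gives $\operatorname{PsAut}(X,B)\cdot\Pi=\operatorname{Big}(X)^+=\operatorname{Eff}(X)$. Property (E) is unchanged if the group is replaced by a subgroup of finite index, since $\Pi$ can be enlarged by finitely many translates.

**Rational boundaries.** Among divisors supported on $\operatorname{Supp}B$, the condition $K_X+\Delta\sim_{\mathbb R}0$ defines a rational affine subspace. The same holds over a base. So $B$ can be approximated by rational Calabi–Yau boundaries $B_0$ with the same support. The pseudo-automorphisms preserving each component of $B$ have finite index in both $\operatorname{PsAut}(X,B)$ and $\operatorname{PsAut}(X,B_0)$. It is therefore enough to prove (E) for rational boundaries.

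## 3. The bounded support theorem

For $0<\epsilon\le\frac12$, let $\mathcal C(d,\epsilon)$ be the class of rationally connected $\epsilon$-lc Calabi–Yau pairs of dimension $d$ whose nonzero coefficients are rational and at least $\epsilon$. This class is preserved by birational contractions.

A reduced divisor $\Sigma$ on a normal projective $m$-fold $Z$ has **complexity at most $C$** if there are a small map $Z\dashrightarrow Z'$ and a very ample divisor $H$ on $Z'$ such that
$$H^m\le C,\qquad \Sigma'\cdot H^{m-1}\le C,$$
where $\Sigma'$ is the strict transform. The zero divisor on a point has complexity $1$.

**Theorem 3.1.** *For all $d,\epsilon$ there is $C=C(d,\epsilon)$ with the following property. Let $(X,B)\in\mathcal C(d,\epsilon)$, and let $P$ be a big $\mathbb R$-Cartier divisor on $X$. Then $P\sim_{\mathbb R}G$ for some $G\ge0$ whose support has complexity at most $C$.*

We first set up a Noetherian induction and prove three lemmas.

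### 3.2. Passing to a generic member

Consider a collection of pairs in $\mathcal C(d,\epsilon)$, possibly equipped with further reduced divisors or morphisms. Suppose that the varieties, the supports of the boundaries, and the further data have bounded degree. They are then fibres of finitely many projective families.

To prove a uniform bound for the collection, we use Noetherian induction. We may assume that there is one smooth irreducible base $T$, in which the given members are dense. It is enough to treat the members over a dense open subset of $T$, and we may make generically finite base changes. Thus we may assume that the components of the marked divisors have geometrically integral fibres, and that there is a simultaneous log resolution $\mathcal W\to T$.

*The geometric generic fibre is then a rationally connected Calabi–Yau pair, for a rational boundary with the prescribed support.*

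To see this, choose one given member, over $t_0$. Extend its crepant boundary on $\mathcal W_{t_0}$ to a divisor $\mathcal D$ on $\mathcal W$, keeping the coefficients. Numerical triviality and rational connectedness are constant in smooth projective families. So $K_{\mathcal W/T}+\mathcal D$ is $\mathbb Q$-linearly trivial on the geometric generic fibre. Pushing forward proves the assertion.

Any finite collection of varieties, maps and divisors constructed from this fibre spreads out after a generically finite base change. After shrinking $T$, the following persist on all fibres:

- normality, contractions and log resolutions;
- the sets of exceptional divisors of the maps;
- $\mathbb Q$-linear equivalences, ampleness and semiampleness.

### Lifting a bounded model

Let $(X,B)\in\mathcal C(d,\epsilon)$ be $\mathbb Q$-factorial. Call $h:X\dashrightarrow Z$ *admissible* if it is either a birational contraction, or a contraction with $B$ big over $Z$.

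For a reduced divisor $\Sigma$ on $Z$, let $h^\sharp\Sigma$ be the reduced divisor on $X$ consisting of:

- the components of $B$;
- the prime divisors whose image is a component of $\Sigma$;
- the prime divisors whose image has codimension at least two in $Z$.

The first step in the next proof is a variant of the lifting of flops in [BDS].

**Lemma 3.3.** *Let $h$ be admissible. Suppose $Z\dashrightarrow Z'$ and $H$ show that $\Sigma$ has complexity at most $C$. Then there are a small map $X\dashrightarrow X'$ and a very ample divisor $H'$ on $X'$ such that $h$ induces a contraction $g:X'\to Z'$, and*
$$H'^d,\qquad g^*H\cdot H'^{d-1},\qquad (h^\sharp\Sigma)'\cdot H'^{d-1}$$
*are bounded in terms of $d,\epsilon,C$.*

*Proof.* If $Z$ is a point, apply (F2) to $(X,B)$. Assume that $m=\dim Z>0$.

*Construction of $X'$.* Take a log resolution $p:W\to X$ that has morphisms to both $Z$ and $Z'$. Choose a rational number $c\in(1-\epsilon,1)$. Let $B_W$ be the strict transform of $B$ plus $c$ times the reduced exceptional divisor. Then $(W,B_W)$ is klt and
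$$K_W+B_W\sim_{\mathbb Q}E\ge0,$$
where the components of $E$ are exactly the $p$-exceptional divisors.

The divisor $B_W$ is big over $Z'$. This is automatic if $h$ is birational. Otherwise it holds because $\operatorname{Supp}B_W\supset\operatorname{Supp}p^*B$. By (F1), an MMP over $Z'$ ends with $g:X'\to Z'$, on which the transform $E'$ of $E$ is semiample over $Z'$.

Let $U\subset Z'$ be an open set, with complement of codimension at least two, that is identified with an open set of $Z$. For divisible $k$, the direct image of $\mathcal O_W(kE)$ on $Z$ is $\mathcal O_Z$. Indeed, $E$ is exceptional over $X$, and in the birational case it is also exceptional over $Z$.

Thus $g_*\mathcal O_{X'}(kE')$ is a sheaf of rational functions on $Z'$ that contains $\mathcal O_{Z'}$ and agrees with it on $U$. By normality it equals $\mathcal O_{Z'}$. Relative semiampleness now forces $E'=0$. The MMP contracts only components of $E$, so $X\dashrightarrow X'$ is small.

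*Bounding $X'$.* Let $H_1\in|H|$ be general. The divisor $g^*H_1$ is reduced, and $(X',B'+\frac12g^*H_1)$ is $\epsilon$-lc. Also $-K_{X'}\sim_{\mathbb Q}B'$ is big over $Z'$. Apply (F2) with $L=\frac12H$. We obtain a very ample $H'$ such that $H'^d$, $\deg\operatorname{Supp}B'$ and $\deg g^*H$ are bounded, where degrees are taken with respect to $H'$.

*Bounding the other divisors.* Choose a finite linear projection $Z'\to\mathbb P^m$. The image of $\Sigma'$ is a hypersurface of degree at most $C$. Hence the prime divisors lying over $\Sigma'$ have total degree at most $C\deg g^*H$.

Combine $X'\to Z'\to\mathbb P^m$ with a general linear projection defined by $H'$. This gives a dominant, generically finite map
$$X'\dashrightarrow\mathbb P^m\times\mathbb P^{d-m},$$
defined in codimension one. Its ramification divisor $R\ge0$ satisfies
$$R\sim K_{X'}+(m+1)g^*H+(d-m+1)H',$$
where the last term is omitted if $m=d$. Since $\deg K_{X'}\le0$, the degree of $R$ is bounded. A prime divisor whose image in $Z'$ has codimension at least two is contracted by this map, so it is a component of $R$.

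Finally, $Z$ and $Z'$ have the same prime divisors. The conditions defining $h^\sharp\Sigma$ can therefore be checked on $Z'$, and we have bounded all its components. ∎

**Lemma 3.4.** *There is $\delta=\delta(d,\epsilon)>0$ with the following property. Let $(X,B)\in\mathcal C(d,\epsilon)$ be $\mathbb Q$-factorial, and let $X\to Z$ be a contraction with $B$ big over $Z$. Then $(Z,\Delta)\in\mathcal C(\dim Z,\delta)$ for some $\Delta$.*

*Proof.* The variety $Z$ is rationally connected. By (F3), the zero divisor on $Z$ has bounded complexity. Lemma 3.3 gives small modifications and a contraction $g:X'\to Z'$. The graph of $g$ has bounded degree, because the Khovanskii–Teissier inequality gives
$$(H'+g^*H)^d\le\big((H'+g^*H)\cdot H'^{d-1}\big)^d.$$

Apply §3.2 to these contractions. By (F4), the target of the geometric generic member has a rational Calabi–Yau boundary. Spread out this boundary together with a log resolution. Over a dense open set we obtain Calabi–Yau boundaries on the $Z'$, with fixed coefficients and a fixed positive lower bound for their log discrepancies. Noetherian induction gives a uniform $\delta$. Take strict transforms on $Z$. ∎

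### Contracting the boundary

**Lemma 3.5.** *Let $(X,B)\in\mathcal C(d,\epsilon)$. Let $\pi:X\to Y$ be a birational morphism to a normal projective variety, whose exceptional divisors are exactly the components of $B$. If $\Sigma$ has complexity at most $C$, then the complexity of $\pi_*\Sigma$ is bounded in terms of $d,\epsilon,C$.*

*Proof.* Choose $X'$ and $H$ as in the definition of complexity. The ramification formula for a finite projection to $\mathbb P^d$ gives
$$B'\cdot H^{d-1}=-K_{X'}\cdot H^{d-1}\le(d+1)C.$$
So $\operatorname{Supp}B'$ has degree at most $(d+1)C/\epsilon$, and §3.2 applies to $(X',B',\Sigma')$.

Replace the geometric generic fibre by a small $\mathbb Q$-factorialization and spread it out. We get a flat family $\mathcal X\to T$ with a $\mathbb Q$-Cartier boundary $\mathcal B$. For a given member $t$, the map $\mathcal X_t\dashrightarrow Y$ is a birational contraction that contracts exactly the components of $\mathcal B_t$.

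Fix one such $t$. Let $\mathcal A$ be any relatively ample Cartier divisor, and let $A_Y$ be the pushforward of $\mathcal A_t$. For divisible $k$,
$$h^0(\mathcal X_t,k\mathcal B_t+\mathcal A_t)\le h^0(Y,A_Y).$$
By semicontinuity, the same bound holds on the geometric generic fibre. Hence $\kappa_\sigma(\mathcal B_{\bar\eta})=0$.

Apply (F5) to $(\mathcal X_{\bar\eta},(1+s)\mathcal B_{\bar\eta})$ for a small rational $s>0$. On the minimal model, the transform of $\mathcal B_{\bar\eta}$ is effective and nef of numerical dimension zero, so it vanishes. This MMP therefore contracts exactly the components of $\mathcal B_{\bar\eta}$.

Spread it out to $\mathcal X\dashrightarrow\mathcal Y$. For each given member in a dense open subset of $T$, the induced map $Y\dashrightarrow\mathcal Y_t$ is small. The transform of $\pi_*\Sigma$ is the fibre of a fixed divisor on $\mathcal Y$. This bounds its complexity, and Noetherian induction finishes the proof. ∎

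### Proof of Theorem 3.1

We use induction on $d$, for all $\epsilon$ at once. The case $d=0$ is trivial. Complexity is invariant under small maps, so we may assume that $X$ is $\mathbb Q$-factorial.

*Step 1: we may assume that $P$ is nef.* Replace $P$ by an effective representative, and apply (F1) to $(X,B+sP)$ for small $s>0$. We get a birational contraction $\varphi:X\dashrightarrow X_1$ such that $P_1=\varphi_*P$ is nef and big, and
$$P=\varphi^*P_1+F$$
with $F\ge0$ exceptional. If $P_1\sim_{\mathbb R}G_1\ge0$, then $P\sim_{\mathbb R}\varphi^*G_1+F$. This divisor is effective and supported on $\varphi^\sharp(\operatorname{Supp}G_1)$. By Lemma 3.3, it is enough to treat $P_1$.

*Step 2: we may also assume that $B\ne0$.* Suppose $B=0$. Then $X$ is not canonical, since otherwise a resolution would have a nonzero pluricanonical form. By (F3), some exceptional divisor $E$ has log discrepancy at most $1-1/I$.

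Extract it by $\pi:\widetilde X\to X$. The crepant boundary is $bE$ with $b\ge1/I$. So $(\widetilde X,bE)$ belongs to $\mathcal C(d,\min\{\epsilon,1/I\})$. By Lemma 3.5, it is enough to treat the nef and big divisor $\pi^*P$.

*Step 3: the threshold.* Now $K_X\equiv-B$ is not pseudo-effective. Let $\tau>0$ be the least number such that $K_X+\tau P$ is pseudo-effective. Since $P$ is nef and big, there is $0\le\Theta\sim_{\mathbb R}\tau P$ with $(X,\Theta)$ klt.

The boundary $\Theta$ is big. By (F1), there are a minimal model $\psi:X\dashrightarrow Y$ of $(X,\Theta)$ and a contraction $f:Y\to Z$ such that
$$K_Y+\Theta_Y\sim_{\mathbb R}f^*L$$
with $L$ ample. As $K_X+\Theta$ is not big, $\dim Z<d$. Moreover,
$$B_Y\sim_{\mathbb R}-K_Y\sim_{\mathbb R}\Theta_Y-f^*L$$
is big over $Z$. So $f$ is admissible for $(Y,B_Y)\in\mathcal C(d,\epsilon)$.

By Lemma 3.4 and induction, $L\sim_{\mathbb R}G_Z\ge0$, where $\operatorname{Supp}G_Z$ has bounded complexity. Since $\psi$ is a minimal model,
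$$K_X+\tau P\sim_{\mathbb R}\psi^*f^*G_Z+F$$
with $F\ge0$ exceptional for $\psi$. Therefore
$$\tau P\sim_{\mathbb R}B+\psi^*f^*G_Z+F.$$
The right side is effective and supported on $\psi^\sharp f^\sharp(\operatorname{Supp}G_Z)$. Two applications of Lemma 3.3 bound the complexity of this divisor in terms of $d$ and $\epsilon$. ∎

## 4. Proof of Theorem A

We may assume that $B$ is rational. Then $(X,B)\in\mathcal C(d,\epsilon)$ for some $\epsilon$. Let $C$ be the constant of Theorem 3.1, and put $\Gamma=\operatorname{PsAut}(X,B)$.

Choose representatives for the finitely many orbits in (F6). They are given by small maps $X\dashrightarrow X_j$ and very ample divisors $H_j$, for $1\le j\le k$. The prime divisors on $X_j$ of $H_j$-degree at most $C$ form a bounded family. Their strict transforms therefore have finitely many classes in $N^1(X)$. Let $\Pi$ be the cone spanned by these classes, for all $j$.

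Let $P$ be big. Theorem 3.1 gives $P\sim_{\mathbb R}G\ge0$, a small map $X\dashrightarrow X'$, and a very ample $H$ on $X'$, such that $H^d\le C$ and $\operatorname{Supp}G$ has degree at most $C$ on $X'$.

Some $\gamma\in\Gamma$ carries the class of the transform of $H$ to that of some $H_j$. The induced small map $X'\dashrightarrow X_j$ identifies two ample divisors up to $\mathbb Q$-linear equivalence, so it is an isomorphism. Every component of $\gamma_*G$ thus has $H_j$-degree at most $C$ on $X_j$.

Hence $\gamma_*[P]\in\Pi$. This proves (E). ∎

## 5. The nef and movable cones, and boundedness

The next lemma is a form of Shokurov's geography of models. The proposition after it is known under the assumption that good minimal models exist [GLSW]. We include proofs, using the method of [B1, II, §3], to show that (MM$_d$) suffices.

**Lemma 5.1.** *Assume (MM$_d$). Let $(X,B)$ be a projective $\mathbb Q$-factorial klt pair of dimension $d$ with rational boundary. Let $X\to S$ be a contraction to a projective variety, with $K_X+B\sim_{\mathbb Q}0$ over $S$. Let $\Pi$ be a cone of divisors spanned by finitely many effective $\mathbb Q$-divisors.*

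*Then $\Pi$ is a finite union of rational polyhedral cones $\Pi_j$ with the following property. There is a birational contraction $\varphi_j:X\dashrightarrow Y_j$ over $S$, with $Y_j$ $\mathbb Q$-factorial, such that for all $D\in\Pi_j$ the map $\varphi_j$ is $D$-nonpositive and $\varphi_{j*}D$ is nef over $S$.*

*The members of $\Pi$ that are big over $S$ have finitely many ample models over $S$.*

*Proof.* We work over $S$ throughout. By the cone theorem, adding the pullback of a sufficiently ample divisor on $S$ shows that (MM$_d$) applies over $S$. A *$D$-MMP* means a $(K_X+B+D)$-MMP.

Let $\mathcal P$ be a polytope of effective divisors $D$ with $(X,B+D)$ klt. We claim that there are finitely many maps such that every $D\in\mathcal P$ has a $D$-MMP ending with one of them. We use induction on $\dim\mathcal P$. By compactness, it is enough to work near one point $D_0$.

Run a terminating $D_0$-MMP. Its steps are also steps of a $D$-MMP for $D$ near $D_0$. So we may assume that $D_0$ is nef. By (F7), write $D_0=\sum r_kN_k$, with $r_k>0$ and $N_k$ nef and Cartier. Put $\alpha=\min r_k$, or $\alpha=1$ if $D_0=0$. Choose $\lambda\in(0,1)$ with $(1-\lambda)\alpha>2d\lambda$. Then
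$$\mathcal P'=(1-\lambda)D_0+\lambda\mathcal P$$
is a neighbourhood of $D_0$ in $\mathcal P$.

Take $D=(1-\lambda)D_0+\lambda D'\in\mathcal P'$. A $D$-negative extremal ray is $D'$-negative. By the bound on lengths of extremal rays, it is spanned by a curve $\ell$ with $D'\cdot\ell\ge-2d$. Thus $D_0\cdot\ell<\alpha$, which forces $N_k\cdot\ell=0$ for all $k$.

The $N_k$ therefore remain nef and Cartier after this step, and the pair with boundary $B+D'$ remains klt. Repeating the argument shows that every $D$-MMP is $D_0$-trivial. It is then also an MMP for each point of the segment $(D_0,D]$. Induction applied to the proper faces of $\mathcal P'$ proves the claim.

Apply the claim to a small cross-section of $\Pi$, obtaining maps $\varphi_j$. Let $\Pi_j$ be the set of $D\in\Pi$ for which $\varphi_j$ is $D$-nonpositive and $\varphi_{j*}D$ is nef. The first condition consists of finitely many rational linear inequalities. So does the second, by (F7).

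If $D\in\Pi_j$ is big, then $\varphi_{j*}D$ is semiample by the basepoint-free theorem. The curves on which it vanishes depend only on the smallest face of $\Pi_j$ containing $D$. This proves the last assertion. ∎

**Proposition 5.2.** *Assume (MM$_d$). A $\mathbb Q$-factorial Calabi–Yau pair of dimension $d$ with property (E) satisfies the nef and movable cone conjectures.*

*Proof.* Put $\Gamma=\operatorname{PsAut}(X,B)$, so that $\operatorname{Eff}(X)=\Gamma\Pi$. Choose effective generators for $\Pi$. Apply Lemma 5.1 with $S$ a point and any rational Calabi–Yau boundary on $X$.

*The movable cone.* For $D\in\Pi_j$, the divisor $D-\varphi_j^*\varphi_{j*}D$ is Nakayama's negative part $N_\sigma(D)$. It vanishes exactly when $[D]\in\overline{\operatorname{Mov}}(X)$ [Nak, III.1]. This is a rational linear condition on $\Pi_j$.

The convex cone $\Pi_M=\Pi\cap\overline{\operatorname{Mov}}(X)$ is thus a finite union of rational polyhedral cones, and hence is rational polyhedral. Since $\operatorname{Mov}^e(X)=\Gamma\Pi_M$, (F8) gives a fundamental domain.

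*The nef cone.* Suppose that $A$ is ample and $\gamma_*A\in\Pi$. The ample model of $\gamma_*A$ is the map $\gamma^{-1}:X\dashrightarrow X$. Only finitely many ample models occur, so all such $\gamma$ lie in finitely many cosets $\gamma_i\operatorname{Aut}(X,B)$.

By (F7), each cone $(\gamma_i^{-1})_*\Pi\cap\operatorname{Nef}(X)$ is rational polyhedral. Let $\Pi_N\subset\operatorname{Nef}^e(X)$ be their sum. Its $\operatorname{Aut}(X,B)$-translates cover the ample cone. By (F8),
$$\operatorname{Amp}(X)^+=\operatorname{Aut}(X,B)\cdot\Pi_N\subset\operatorname{Nef}^e(X).$$
The reverse inclusion follows from (F7). Now (F8) gives the fundamental domain. ∎

**Theorem B** follows from Theorem A and Proposition 5.2.

### Proof of Theorem C

After perturbing the boundaries and decreasing $\epsilon$, it is enough to treat $(X,B)\in\mathcal C(d,\epsilon)$.

Apply Theorem 3.1 to an ample divisor on $X$. We obtain an ample effective $\mathbb R$-divisor $G$ and a bounded small modification $X'$ on which $\operatorname{Supp}G$ has bounded degree. The support of $B'$ also has bounded degree, as in Lemma 3.5.

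Apply §3.2. Replace the geometric generic fibre by a small $\mathbb Q$-factorialization, and spread it out to $\mathcal X\to T$. Let $\mathcal D_i$ be the components of the marked divisor corresponding to $\operatorname{Supp}G$. For each given member $t$, the original variety $X$ is the ample model of a divisor
$$G_t=\sum a_i\mathcal D_{i,t},\qquad a_i\ge0,$$
on $\mathcal X_t$. The coefficients $a_i$ depend on the member.

Apply Lemma 5.1 to the cone spanned by the $\mathcal D_{i,\bar\eta}$. Let $\sigma$ be a face of some $\Pi_j$, and choose rational generators for it. By (Ab$_d$), their transforms on $Y_j$ are semiample. Their sum defines a contraction $Y_j\to Z_\sigma$. Each transform is $\mathbb Q$-linearly equivalent to the pullback of a semiample divisor on $Z_\sigma$, and the sum of these divisors is ample.

Spread out these finitely many data, together with common resolutions and the inequalities expressing nonpositivity for the generators. After shrinking $T$, the following holds for every $t$. If $(a_i)$ lies in the relative interior of $\sigma$, then $\varphi_{j,t}$ is $G_t$-nonpositive, and the transform of $G_t$ is $\mathbb R$-linearly equivalent to the pullback of an ample divisor on $Z_{\sigma,t}$.

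By uniqueness of ample models, $X\cong Z_{\sigma,t}$. Under this isomorphism, $\operatorname{Supp}B$ is the pushforward of the marked boundary support. There are finitely many $\sigma$, so Noetherian induction proves log boundedness.

For the last assertion, (F3) shows that every rationally connected Calabi–Yau pair $(X,0)$ of dimension $d$ is $1/I(d)$-lc. ∎

## 6. Descent, and the proofs of Theorems D and E

Descent of the cone conjecture under finite quotients is studied in [Gac]. We use the following consequence of the Siegel property.

**Lemma 6.1.** *Let $V,\mathcal K,\Pi$ be as in (F8). Let a group $\widetilde\Gamma$ act on $V$, preserving $\mathcal K$ and the lattice. Let $\Gamma$ and $G$ be subgroups, with $G$ finite and $\mathcal K\subset\Gamma\Pi$. Let $N$ be the kernel of $\Gamma\to GL(V)$.*

*Assume that the lifts to $\widetilde\Gamma$ of any homomorphism $G\to GL(V)$ form finitely many $N$-conjugacy classes. Then there are $\gamma_1,\dots,\gamma_s\in\Gamma$ such that*
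$$\mathcal K\cap V^G\subset Z_\Gamma(G)\cdot\bigcup_i(\gamma_i\Pi\cap V^G),$$
*where $Z_\Gamma(G)$ is the centralizer of $G$ in $\Gamma$.*

*Proof.* Write $x\in\mathcal K\cap V^G$ as $x=\gamma p$, with $\gamma\in\Gamma$ and $p\in\Pi\cap\mathcal K$. Define $\rho_\gamma(g)=\gamma^{-1}g\gamma$ for $g\in G$.

Each $\rho_\gamma(g)$ fixes $p$. By the Siegel property, the induced homomorphisms $G\to GL(V)$ range over a finite set as $x$ varies. The hypothesis then gives $\gamma_1,\dots,\gamma_s$, independent of $x$, such that $\rho_\gamma=\rho_{\gamma_i n}$ for some $i$ and some $n\in N$.

The element $z=\gamma(\gamma_i n)^{-1}$ centralizes $G$. Thus $z^{-1}x=\gamma_i p$ lies in $\gamma_i\Pi\cap V^G$. ∎

A finite cover is *quasi-étale* if it is étale in codimension one. We give it the pulled-back boundary.

**Corollary 6.2.** *Property (E) descends along quasi-étale Galois covers $\widetilde X\to X$ of Calabi–Yau pairs.*

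*Proof.* Let $G$ be the Galois group, and take $\Gamma=\widetilde\Gamma=\operatorname{PsAut}(\widetilde X,\widetilde B)$. We check the hypothesis of Lemma 6.1.

A finite subgroup of the image of $\Gamma$ fixes an integral class in the interior of the movable cone. The ample model of this class is a small modification of $\widetilde X$. The stabilizer of the class in $\Gamma$ is the automorphism group of that numerically polarized pair. It is an algebraic group of finite type, and its identity component lies in $N$.

Homomorphisms from a finite group to a complex algebraic group form finitely many conjugacy classes under the identity component. Indeed, they form a scheme of finite type whose orbits are open [Bri]. So Lemma 6.1 applies.

Pullback identifies $N^1(X)$ with $N^1(\widetilde X)^G$. Averaging over $G$ identifies the corresponding effective and big cones. The centralizer of $G$ acts on $(X,B)$ by pseudo-automorphisms. Hence (E) holds for $(X,B)$. ∎

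### Proof of Theorem E

**(1)** We may assume that $B$ is rational. By [MW, Theorem 1.3], every Calabi–Yau pair has a quasi-étale cover
$$(F,B_F)\times Y,$$
where $F$ is rationally connected and $Y$ is canonical with $K_Y\sim0$. Choose such a cover of $(X,B)$ with $\dim F$ minimal.

Every quasi-étale cover $F'$ of $F$ is rationally connected. Indeed, apply the same theorem to $F'$. Minimality forces the new second factor to be a point, so $F'$ is dominated by a rationally connected variety.

Let $\widehat X\to X$ be the Galois closure of $F\times Y\to X$. By purity, $\widehat X\to F\times Y$ corresponds to a normal subgroup of finite index in $\pi_1(F_{\rm reg})\times\pi_1(Y_{\rm reg})$. Intersecting this subgroup with the two factors gives quasi-étale covers $\widehat F$ and $\widehat Y$. Both arrows in
$$\widehat F\times\widehat Y\longrightarrow\widehat X\longrightarrow X$$
are quasi-étale and Galois.

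Since $\widehat F$ is rationally connected, the class group of the product is the direct sum of the class groups of its factors. Restriction to general fibres shows that its effective cone is the product of their effective cones.

Theorem A gives (E) for the pair on $\widehat F$. The hypothesis gives (E) for $\widehat Y$ when $\dim Y\le m$. In that case the product has (E), and two applications of Corollary 6.2 give (E) for $(X,B)$. This covers the case $\dim X\le m$. It also covers the case $\dim X=m+1$ with $B\ne0$, since then $\dim F>0$.

Finally, suppose $X$ is uniruled of dimension $m+1$ and $B=0$. Then $X$ is not canonical. Extract the finitely many divisors of log discrepancy less than one. The resulting pair has nonzero boundary, so it has (E). Its pseudo-automorphisms preserve the set of extracted divisors, and therefore descend to $X$. Pushing forward its cone $\Pi$ proves (E) for $X$.

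**(2)** The effective cone conjecture holds in dimension at most two by [Tot] and [GLSW]. Apply (1) with $m=2$, and then Proposition 5.2. If $B\ne0$, then $K_X$ is not pseudo-effective, so $X$ is uniruled.

**(3)** Compare [Lut] for double covers of threefolds. Let $\Delta$ be the branch boundary on $X/G$. Then $(X/G,\Delta)$ is a rationally connected Calabi–Yau pair, so it has (E).

Put $U=(X/G)_{\rm reg}\setminus\operatorname{Supp}\Delta$. Its fundamental group is finitely generated, and is unchanged by removing closed subsets of codimension at least two. Thus $\operatorname{PsAut}(X/G,\Delta)$ permutes the finitely many isomorphism classes of étale covers of $U$ of degree $|G|$. By normalization, a subgroup of finite index lifts to pseudo-automorphisms of $X$.

As $G$ acts trivially on $N^1(X)$, pullback identifies the effective cones of $X/G$ and $X$. So $X$ has (E), and Proposition 5.2 gives the rest. ∎

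### Proof of Theorem D

The passage from the generic fibre to the total space follows the strategy of [LZ, Li].

Let $f:X\to S$ be the contraction defined by $K_X+B$. Replace $(X,B)$ by a $\mathbb Q$-factorial terminalization. Choose a nearby rational boundary $B_0$ with the same support, such that $(X,B_0)$ is terminal and klt, and $K_X+B_0\sim_{\mathbb Q}0$ over $S$. For either boundary, the prime divisors of $X$ are exactly the divisors over $X$ of log discrepancy at most one.

*The generic fibre.* Put $k=\mathbb C(S)$, $F=X_{\bar k}$ and $\Gamma=\operatorname{PsAut}(F,B_0|_F)$. Theorem A gives (E) for $(F,B_0|_F)$.

The kernel of the action of $\Gamma$ on $N^1(F)$ preserves an ample class on a small $\mathbb Q$-factorialization. It is a linear algebraic group, since $F$ is rationally connected. By (F4) it is finite. By (F8), $\Gamma$ is then finitely generated.

Consequently $\operatorname{Gal}(\bar k/k)$ acts on both $\Gamma$ and $N^1(F)$ through a finite quotient $G$. The group $\widetilde\Gamma=\Gamma\rtimes G$ acts on $N^1(F)$ with finite kernel, so Lemma 6.1 applies. The centralizer of $G$ in $\Gamma$ is the group $\Gamma_k$ of elements defined over $k$. We conclude that $\operatorname{Big}(X_k)$ is covered by the $\Gamma_k$-translates of a cone spanned by finitely many effective divisors.

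*Extension to $X$.* Each $\gamma\in\Gamma_k$ is a birational self-map of $X$ over $S$. Choose a rational $n$-canonical form $\omega$ such that
$$\operatorname{div}(\omega)+nB_0=f^*L$$
with $L$ Cartier. Then $\gamma^*\omega=u\omega$ for some $u\in k^*$.

On a general fibre $X_s$, the induced form $\omega_s$ has finite positive integral $\int|\omega_s|^{2/n}$, because the pair is klt. This integral is invariant under birational maps. So $|u(s)|=1$ for general $s$, and $u$ is constant.

The log discrepancy of a divisor $E$ over $(X,B_0)$ is
$$1+\frac{\operatorname{ord}_E\omega-\operatorname{ord}_Ef^*L}{n}.$$
It is therefore preserved by $\gamma$. Hence $\gamma$ is small and preserves $B_0$. A subgroup $\Gamma'\subset\Gamma_k$ of finite index preserves $B$.

*The relative big cone.* A divisor numerically trivial on $X_k$ is $\mathbb Q$-linearly trivial there. So the kernel of $N^1(X/S)\to N^1(X_k)$ is spanned by finitely many vertical prime divisors. The negative of a vertical prime divisor is equivalent over $S$ to an effective divisor: add the pullback of a Cartier divisor containing its image.

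It follows that there is a cone $\Pi$, spanned by finitely many effective divisors on $X$, such that
$$\operatorname{Big}(X/S)\subset\Gamma'\Pi.$$

*Finiteness.* Let $(X',B')$ be a projective klt pair crepant birational to $(X,B)$. Its prime divisors have log discrepancy at most one. Thus $\varphi:X\dashrightarrow X'$ is a birational contraction, and $B'=\varphi_*B$. The map is over $S$, since $K_{X'}+B'$ is semiample with the same ample model as $K_X+B$.

If $A$ is ample on $X'$, then $\varphi$ is the ample model over $S$ of $\varphi^*A$. After composing with an element of $\Gamma'$, we may assume that this class lies in $\Pi$. Lemma 5.1 leaves finitely many possibilities for $\varphi$, and hence for $(X',B')$. ∎
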